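\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Fo}{\mathfrak F}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hef}{H_{\rm eff}}
\newcommand{\Eef}{E_{\rm eff}}
\newcommand{\tc}{\widetilde\chi}
\newcommand{\tE}{\widetilde E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Effective dynamics and radiation in non-relativistic QED]
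{Effective dynamics and radiation of an electron in non-relativistic QED at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a spinless electron in non-relativistic QED, moving in an external potential $V(\e x)$. For every value of the fine structure constant, we prove that the mass shell $E(p)$ is $C^3$ near $p=0$, that the renormalized mass is finite, and that dressed one-electron states follow the dynamics of $E(-i\nabla)+V(\e x)$ with an error of order $\e t\sqrt{\ln(1/\e t)}$. We prove a matching lower bound, so the one-particle description holds in norm for $t\ll\e^{-1}$ and fails for $t\sim\e^{-1}$. On the latter time scale we obtain a norm approximation by including the coherent state of the classical radiation field, and we derive the classical motion of the electron.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how long, and how accurately, a dressed electron in a slowly varying potential is described by the one-particle Hamiltonian
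\begin{equation}\label{Heff}
\Hef=E(-i\nabla_x)+V(\e x),
\end{equation}
where $E$ is the dispersion law of translation-invariant non-relativistic quantum electrodynamics (QED). The force is of order $\e$, so the natural time scale is $t\sim\e^{-1}$. We find the exact order of the error up to this time scale, and we identify the photons responsible for it. The fine structure constant $\alpha>0$ is arbitrary.

The closest earlier result is due to Bach, Chen, Faupin, Fr\"ohlich and Sigal \cite{BCFFS}. They assume that $\alpha\le\alpha_\delta\ll1$, that $\widehat V$ is integrable with compact support, and that the normalized initial wave function obeys $\|\nabla u\|\le\e^\kappa$, $0\le\kappa<\frac13$. Their error bound is
\[
C_\delta\big(\e^{\frac13-\frac\delta2+\kappa}\,t+\e^{\frac43-\frac\delta2}\,t^2\big),
\]
which is never small beyond $t=\e^{-2/3}$. For massive bosons, where a spectral gap suppresses radiation, Teufel and Spohn \cite{TS} reach $t\sim\e^{-1}$. Massless fields coupled to heavy, slow particles, for which radiation is a small correction, are treated in \cite{TT,Te}.

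The mass shell is known to be $C^2$ for small $\alpha$ \cite{BCFS,Ch,CFP,FP}; see \cite{AH,DP} for higher regularity in the weakly coupled Nelson model. At arbitrary coupling, Hasler and Siebert construct ground states at $p=0$ and, after infrared renormalization, at almost every $|p|<1$ \cite{HS1,HS2}. Futakuchi \cite{Fu} bounds the renormalized mass from below, leaving open both its finiteness and the differentiability of $E$.

We use the model of \cite{BCFFS}. Let $\Fo$ be the Fock space over $\hh=L^2(\R^3\times\{1,2\})$, with vacuum $\Omega$, and put $\phi(h)=b^*(h)+b(h)$, $W(h)=e^{b^*(h)-b(h)}$, $H_f=d\Gamma(|k|)$, $P_f=d\Gamma(k)$. Let $\one_{a,b}$ be the indicator function of $\{a\le|k|<b\}$. We choose real polarization vectors $e_\lambda(k)$ that depend only on the line through $k$, and set
\[
g(k,\lambda)=\sqrt\alpha\,|k|^{-1/2}\,\one_{0,1}(k)\,e_\lambda(k).
\]
The Hamiltonian on $L^2(\R^3)\otimes\Fo$ is
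\[
H^V=\tfrac12\big(-i\nabla_x+\phi(e^{-ikx}g)\big)^2+H_f+V(\e x).
\]
We assume that $V$ is real and that
\begin{equation}\label{Vhyp}
V(q)=\int e^{i\eta\cdot q}\,d\widehat V(\eta),\qquad \int(1+|\eta|^2)\,d|\widehat V|(\eta)<\infty .
\end{equation}
Conjugating with $e^{ix\cdot P_f}$ and taking the Fourier transform in $x$, we identify the Hilbert space with $L^2(\R^3_p)\otimes\Fo$. The total momentum $P$ becomes multiplication by $p$, the rescaled electron position $X=\e x$ becomes $i\e\nabla_p$, and
\[
H^V=H(P)+V(X),\qquad H(p)=\tfrac12\big(p-P_f+\phi(g)\big)^2+H_f .
\]
We work in this representation throughout. Put $E(p)=\inf\operatorname{spec}H(p)$. We use two results of Hiroshima \cite{Hi}, valid for all $\alpha$. The operator $H(p)$ is self-adjoint on $D(P_f^2)\cap D(H_f)$, with or without an infrared cut-off, and $H(0)$ has at most one ground state up to scalar multiples.

The photon cloud of a charge with velocity $y$, $|y|<1$, is described by
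\[
\omega_y=|k|-y\cdot k,\qquad f_y=-\frac{y\cdot g}{\omega_y},\qquad f(p):=f_{\nabla E(p)} .
\]
Let $\Psi_\s(p)$ be the real normalized ground state of the fiber Hamiltonian with infrared cut-off $\s$, defined in Section \ref{sec2}.

\begin{theorem}\label{thm1}
For every $\alpha>0$ there is a ball $\cS=\{|p|\le p_\alpha\}$, with $p_\alpha>0$ and $p_\alpha\to1$ as $\alpha\to0$, such that the following holds on a neighborhood of $\cS$.
\begin{enumerate}
\item $E\in C^{3,\theta}$ for all $\theta<1$, $|\nabla E|<1$, and $D^2E$ is positive definite. The renormalized mass $m_{\rm ren}=E''(0)^{-1}$ satisfies $1\le m_{\rm ren}\le1+C\alpha$, with a universal constant $C$.
\item The limit $\Phi(p)=\lim_{\s\to0}W(-\one_{\s,1}f(p))\Psi_\s(p)$ exists in $\Fo$ along a dyadic sequence of cut-offs.
\end{enumerate}
\end{theorem}

Fix a smooth function $0\le\chi\le1$ supported in the interior of $\cS$. As in \cite{BCFFS}, the dressed states with infrared parameter $\rho$ are
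\[
\Phi^\rho(p)=W(\one_{\rho,1}f(p))\Phi(p),\qquad (\cJ^\rho u)(p)=\chi(p)\,\widehat u(p)\,\Phi^\rho(p).
\]
In \eqref{Heff} we replace $E$ by a fixed function $\Eef\in C_c^{3,3/4}(\R^3)$ that equals $E$ near $\cS$ and satisfies $|\nabla\Eef|<1$. The error of the effective dynamics is the operator norm
\[
d_\rho(t)=\big\|e^{-itH^V}\cJ^\rho-\cJ^\rho e^{-it\Hef}\big\| .
\]

\begin{theorem}\label{thm2}
Let $\alpha>0$ and assume \eqref{Vhyp}.
\begin{enumerate}
\item For $\rho=\e$ and all $0<\e<\frac13$, $t\ge1$,
\[
d_\e(t)\le C\,\e t\,\sqrt{\ln\big(2+(\e t)^{-1}\big)} .
\]
\item If $V$ is not constant and $\chi\ne0$, there are $c,\tau_0,\e_0>0$ such that, for all $\e\le\e_0$, $\e^2\le\rho\le\e^{3/5}$ and $1\le t\le\tau_0/\e$,
\[
d_\rho(t)\ge c\,\e t\,\sqrt{\ln\big(2+(\e t)^{-1}\big)} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
No regularity of the initial wave function is needed in (1). By (2), the choice $\rho=\e$ is optimal in the stated range, and the norm approximation fails at $t=\tau_0/\e$. This range contains the choice $\rho=\e^{2/3-\delta}$ of \cite{BCFFS} when $\delta\le\frac1{15}$.

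Any other real extension of $E|_\cS$, such as $E$ itself, changes $d_\rho(t)$ by $O(\e t)$ only. This follows from Duhamel's formula and $[V(X),\chi_1(P)]=O(\e)$, where $\chi_1\in C_c^\infty(\cS)$ equals $1$ on $\operatorname{supp}\chi$.
\end{remark}

We next describe the solution for $t\sim\e^{-1}$. For $z=(q,p)\in\R^6$, let $(q_t,p_t)$ solve
\[
\dot q_t=\e\nabla\Eef(p_t),\qquad \dot p_t=-\e\nabla V(q_t),\qquad (q_0,p_0)=z .
\]
While $p_t\in\cS$, put $\omega_t=\omega_{\nabla E(p_t)}$ and $f_t=f(p_t)$, and define $\beta_t\in\hh$ and $\vartheta_t\in\R$ by
\begin{equation}\label{Maxwell}
\begin{aligned}
i\dot\beta_t&=\omega_t(\beta_t-f_t),&\beta_0&=\one_{\rho,1}f_0,\\
\dot\vartheta_t&=\re\la\omega_tf_t,\beta_t-f_t\ra,&\vartheta_0&=0 .
\end{aligned}
\end{equation}
The first line is Maxwell's equation for a charge on this trajectory, with positions measured from the charge. The pairing in the second line is an absolutely convergent integral. Set
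\[
\Gamma_t(z)=e^{i\vartheta_t}\,W(\beta_t)\,\Phi(p_t),\qquad\text{so that}\quad\Gamma_0(z)=\Phi^\rho(p).
\]
Let $\Lambda_T$ be the set of $z$ for which either $\chi(p)=0$, or $p_t\in\cS$ for all $0\le t\le T/\e$. It does not depend on $\e$. We put $\chi(p)\Gamma_t(z)=0$ if $\chi(p)=0$.

Initial data are built from the wave packets
\[
\varphi_z(x)=(\e/\pi)^{3/4}e^{ip\cdot x-|\e x-q|^2/2\e},\qquad Q\mu=\int\varphi_z\otimes\mu(z)\,dm(z).
\]
Here $m$ is either a unit point mass or the Liouville measure $(2\pi\e)^{-3}dz$, and $\mu\in L^2(m)$ may be vector-valued. In both cases $\|Q\|=1$. For the Liouville measure $QQ^*=1$, so every $u\in L^2(\R^3)$ is of the form $Q\mu$.

\begin{theorem}\label{thm3}
Let $\alpha>0$, $T>0$, $\theta<\frac1{10}$, and assume \eqref{Vhyp}. There is $C$ such that, for all $0<\e<\frac13$, $\e^2\le\rho\le\e^{3/5}$, $0\le t\le T/\e$, and all scalar $\mu\in L^2(m)$ vanishing outside $\Lambda_T$,
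\[
\big\|e^{-itH^V}\cJ^\rho Q\mu-e^{-it\Hef}\,Q\big(\chi(p)\,\Gamma_t\,\mu\big)\big\|\le C\,\e^\theta\,\|\mu\| .
\]
\end{theorem}

Thus each wave packet evolves under $\Hef$ and carries the classical field of its own trajectory. The radiation does not affect the macroscopic motion.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm3}, let $m$ be the Liouville measure, $\|u\|=1$, $\chi(P)u=u$, and $\Psi(t)=e^{-itH^V}\cJ^\rho u$. For $a_1,a_2\in C_c^\infty(\R^3)$,
\begin{multline*}
\Big|\la\Psi(t),a_1(X)a_2(P)\Psi(t)\ra-\int a_1(q_t)a_2(p_t)\,|Q^*u|^2\,dm\Big|\\
\le C\big(\e^\theta+\|\one_{\Lambda_T^c}Q^*u\|\big).
\end{multline*}
\end{corollary}

\begin{remark}
For small $\alpha$, the ball $\cS$ contains any prescribed compact subset of $\{|p|<1\}$. For large $\alpha$, its radius comes from a compactness argument, and we prove nothing about larger momenta. We do not claim that the exponent $\frac1{10}$ is optimal.
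\end{remark}

\subsection{Outline of the argument}
We split the photons into hard and soft ones at a frequency $\s$. The soft photons shift the momentum of the hard system by an operator $D$ of size $\s$. Expanding the hard ground state to first order in $D$ reduces the problem to an explicitly solvable soft Hamiltonian, with an error of order $\s^2$ (Lemma \ref{lemI}). We use this reduction twice.

In Section \ref{sec3} we take $\s\approx\e^{3/5}$. The hard photons then follow the electron adiabatically, and the soft photons are driven by a classical current, as in the Bloch--Nordsieck picture \cite{BN}. This proves Theorem \ref{thm3}. Cut-offs depending on $\e$ are used for a similar purpose in \cite{TT,Te}. Theorem \ref{thm2} is deduced in Section \ref{sec4}.

In Section \ref{sec5} we use the reduction to pass from the cut-off $\s$ to $\s/2$. Induction over infrared scales is Pizzo's method \cite{Pi,CFP,FP}. The difference here is that the small parameter is $\s$ rather than $\alpha$, because the error $\s^2$ is much smaller than the gap $\s$. At large coupling, the induction is started with the help of Appendices \ref{appA} and \ref{appB}.

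\section{Infrared cut-off and the dressed states}\label{sec2}

Let $\Fo_\s\subset\Fo$ be the Fock space of the modes $|k|\ge\s$. On $\Fo_\s$ we define
\[
H_\s(p)=\tfrac12v^2+H_f,\qquad v=p-P_f+\phi(\one_{\s,1}g),\qquad E_\s(p)=\inf\operatorname{spec}H_\s(p),
\]
so that $E_0=E$. These operators commute with complex conjugation, and
\begin{equation}\label{shift}
H_\s(p+k)=H_\s(p)+k\cdot v+\tfrac12k^2 .
\end{equation}
We abbreviate
\[
L=H_\s(p)-E_\s(p),\qquad w=\nabla_pL=v-\nabla E_\s(p).
\]
Note that $\|w\psi\|\le C(\|L\psi\|+\|\psi\|)$. The symbol $\partial^m$ denotes any partial derivative of order $m$ in $p$. We often use the standard bound
\begin{equation}\label{Hfbound}
\|\phi(h)\psi\|\le2\||k|^{-1/2}h\|\,\|H_f^{1/2}\psi\|+\|h\|\,\|\psi\| .
\end{equation}

For $0\le\s'<\s$ we factor $\Fo_{\s'}=\Fo_\s\otimes\Fo^s$, where $\Fo^s$ carries the soft modes $\s'\le|k|<\s$. Let $H_f^s$, $P_f^s$ and $N$ be the energy, momentum and number operators on $\Fo^s$. By scaling,
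\[
\|\one_{\s',\s}\,\omega_y^{1/2}f_y\|^2=(\s-\s')\,\mathsf c(y),
\]
where $\mathsf c$ is smooth on $\{|y|<1\}$ and $\mathsf c(0)=0$. Put
\[
D=P_f^s-\phi(\one_{\s',\s}g),\qquad K_y=H_f^s-y\cdot D+(\s-\s')\,\mathsf c(y).
\]
For $\s'>0$ we have $K_y=W(\one_{\s',\s}f_y)\,d\Gamma(\omega_y)\,W(\one_{\s',\s}f_y)^*$. If $|y|\le\nu<1$, then $D$ and $K_y$ map $D(N^{m+1})$ to $D(N^m)$ with norm at most $C_m\s$. Expanding the square gives
\begin{equation}\label{split}
H_{\s'}(p)=\tE+L+K_{\nabla E_\s}-w\cdot D+\tfrac12D^2,\qquad \tE:=E_\s-(\s-\s')\,\mathsf c(\nabla E_\s).
\end{equation}

For a smooth function $F(p)\in D(H_\s(p))$, define $\cI[F]:\Fo^s\to\Fo_{\s'}$ by
\[
\cI[F]\xi=F\otimes\xi-\partial_jF\otimes D_j\xi .
\]
Repeated indices are summed. Let $\|F\|_*=\|F\|+\|\nabla F\|+\|L\nabla F\|$.

\begin{lemma}\label{lemI}
If $E_\s$ is smooth near $p$, $|p|\le1$, and $|\nabla E_\s(p)|\le\nu<1$, then
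\[
\big\|\big(H_{\s'}(p)\,\cI[F]-\cI[F]\,(\tE+K_{\nabla E_\s})-\cI[LF]\big)\xi\big\|\le C\s^2\|F\|_*\,\|(N+1)^3\xi\| .
\]
\end{lemma}

\begin{proof}
By \eqref{split} and $\partial_j(LF)=L\partial_jF+w_jF$, the vector on the left equals
\[
\tfrac12F\otimes D^2\xi+w_i\partial_jF\otimes D_iD_j\xi-\partial_jF\otimes\big([K_{\nabla E_\s},D_j]+\tfrac12D^2D_j\big)\xi .
\]
Each term contains at least two factors $D$ or $K$.
\end{proof}

The following proposition is proved in Section \ref{sec5}.

\begin{proposition}\label{prop}
For every $\alpha>0$ there are $\s_0\in(0,\frac12)$, $\nu<1$ and a closed ball $\cS_+$ about $0$, whose radius tends to $1$ as $\alpha\to0$, with the following properties. For $p\in\cS_+$ and $\s=2^{-n}\s_0$, $E_\s(p)$ is a simple isolated eigenvalue, with a real normalized eigenvector $\Psi_\s(p)$ that is smooth in $p$, and $|\nabla E_\s|\le\nu$. Uniformly in $p$ and $n$, and for every $\delta>0$:
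\begin{enumerate}
\item $E_\s\to E$ in $C^{3,\theta}(\cS_+)$ for all $\theta<1$, $D^2E$ is positive definite, and
\[
|\nabla E_\s-\nabla E|\le C\s,\qquad |E-E_\s+\s\,\mathsf c(\nabla E)|\le C_\delta\s^{2-\delta}.
\]
\item $\|\Psi_{\s/2}-\Psi_\s\otimes W(\one_{\s/2,\s}f(p))\Omega\|\le C\s|\ln\s|^{1/2}$.
\item $\|\nabla\Psi_\s\|\le C|\ln\s|^{1/2}$, and $\|\partial^m\Psi_\s\|\le C_\delta\s^{1-m/2-\delta}$ for $m=2,3$.
\item The reduced resolvent $S_\s=L^{-1}(1-|\Psi_\s\ra\la\Psi_\s|)$ satisfies $\|\partial^mS_\s\|\le C_m\s^{-1-m/2}$ for $m\ge0$.
\end{enumerate}
\end{proposition}

We take for $\cS$ a slightly smaller concentric ball. By (2), the vectors $W(-\one_{\s,1}f(p))\Psi_\s(p)$ form a Cauchy sequence. Summing the increments, we find for $\rho\le\s$ that
\begin{equation}\label{Phi}
\begin{aligned}
\|\Phi(p)-W(-\one_{\s,1}f(p))\Psi_\s(p)\|&\le C\s|\ln\s|^{1/2},\\
\|\Phi^\rho(p)-\Psi_\s(p)\otimes W(\one_{\rho,\s}f(p))\Omega\|&\le C\s|\ln\s|^{1/2}.
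\end{aligned}
\end{equation}
In \cite{BCFFS} the Weyl operator contains $\nabla E_\s$ instead of $\nabla E$. By (1) and \eqref{Hfbound}, this does not change the limit.

In Appendix \ref{appA} we prove that, for all $\s\ge0$ and $p\in\R^3$,
\begin{equation}\label{mass}
E_\s(p)\ge E_\s(0)+\frac{p^2}{2+C(\alpha+E_\s(p))},
\end{equation}
with a universal constant $C$. Since $E(0)\le\frac12\|g\|^2\le C\alpha$, this gives $m_{\rm ren}\le1+C\alpha$. By \eqref{shift}, $E(p)-\frac12p^2$ is concave, so $m_{\rm ren}\ge1$. Theorem \ref{thm1} therefore follows from Proposition \ref{prop} and \eqref{mass}.

\section{The time scale $t\sim\e^{-1}$}\label{sec3}

In this section $0\le t\le T/\e$, and constants may depend on $T$. Put $Q_t=e^{-it\Hef}Q$. For a function $F=\int e^{i\eta\cdot}\,d\widehat F(\eta)$ on $\R^3$ with values in a Hilbert space, let $[F]=\int|\eta|\,d\|\widehat F\|(\eta)$. If $F$ is supported in a fixed ball, then $[F]\le C\|F\|_{H^{8/3}}\le C\|F\|_{C^{2,3/4}}$.

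The next lemma is a form of Egorov's theorem. Its proof is a Gronwall argument in the spirit of \cite{GP}.

\begin{lemma}\label{lemQ}
Regard functions of $q_t$ and $p_t$ as multiplication operators on $L^2(m)$. Then
\[
\|F(P)Q_t-Q_tF(p_t)\|+\|F(X)Q_t-Q_tF(q_t)\|\le C\e^{1/2}[F].
\]
The same bound holds on vector-valued $\mu$.
\end{lemma}

\begin{proof}
Let $A$ and $A'$ be triples of commuting self-adjoint operators, and let $Y$ be bounded. Then
\[
e^{i\eta\cdot A}Y-Ye^{i\eta\cdot A'}=i\int_0^1e^{is\eta\cdot A}\,\eta\cdot(AY-YA')\,e^{i(1-s)\eta\cdot A'}ds,
\]
and hence
\begin{equation}\label{Lip}
\|F(A)Y-YF(A')\|\le C[F]\,\|AY-YA'\| .
\end{equation}
It remains to bound $n(t)=\|XQ_t-Q_tq_t\|+\|PQ_t-Q_tp_t\|$. The vectors $(X_j-q_j)\varphi_z$ and $(P_j-p_j)\varphi_z$ are phase space translates of fixed functions of norm $C\e^{1/2}$. The resolution of the identity for these translates gives $n(0)\le C\e^{1/2}$. Moreover,
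\begin{align*}
\partial_t\,e^{it\Hef}(XQ_t-Q_tq_t)&=\e\,e^{it\Hef}\big(\nabla\Eef(P)Q_t-Q_t\nabla\Eef(p_t)\big),\\
\partial_t\,e^{it\Hef}(PQ_t-Q_tp_t)&=-\e\,e^{it\Hef}\big(\nabla V(X)Q_t-Q_t\nabla V(q_t)\big).
\end{align*}
The right sides are bounded, so $n(t)$ is finite. Since $[\nabla\Eef]$ and $[\nabla V]$ are finite, \eqref{Lip} gives $n(t)\le n(0)+C\e\int_0^tn(s)\,ds$. Gronwall's inequality completes the proof.
\end{proof}

We also need bounds on the classical field. Put $r_t=\beta_t-\one_{\rho,1}f_t$ and $U_{t,s}=\exp(-i\int_s^t\omega_{s'}ds')$. By \eqref{Maxwell},
\begin{equation}\label{r}
r_t=i\int_0^tU_{t,s}\,\omega_sf_s\,ds\quad(|k|<\rho),\qquad r_t=-\int_0^tU_{t,s}\,\dot f_s\,ds\quad(|k|\ge\rho).
\end{equation}
We have $\omega_t\ge(1-\nu)|k|$, $|\dot\omega_t|\le C\e|k|$, and $|\partial_t^jf_t|\le C\e^j|k|^{-3/2}$ for $j\le2$. Estimating directly, or after one integration by parts, we obtain
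\begin{equation}\label{rbound}
|r_t|\le C\min(t,|k|^{-1})\times\begin{cases}|k|^{-1/2},&|k|<\rho,\\ \e|k|^{-3/2},&|k|\ge\rho.\end{cases}
\end{equation}
In particular $\|\beta_t\|^2\le C|\ln\e|$.

For a set $I$ of momenta, let $\la\cdot,\cdot\ra_I$ be the scalar product restricted to $I$, and let $\vartheta^I_t$ be the corresponding part of $\vartheta_t$. On $\{|k|\ge\rho\}$ we have $\omega r=i\dot r+i\dot f$, and $f$ is real. Therefore
\begin{equation}\label{phase}
\vartheta_t^I+\im\la f_t,r_t\ra_I=\int_0^t\im\la\dot f_s,r_s\ra_I\,ds\qquad\text{if }I\subset\{|k|\ge\rho\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3}]
We may assume that $\e$ is small and that $\|\mu\|=1$. Choose $\s=2^{-n}\s_0$ in $[\e^{3/5},2\e^{3/5})$, and let $\s'=0$. In this proof, $O(a)$ denotes a quantity bounded by $C_\delta\e^{-\delta}a$ for every $\delta>0$. For operators, such a bound is understood after multiplication on the right by a fixed negative power of $N+1$.

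\smallskip
\noindent\emph{Step 1. The soft photons.}
Let $K(p)=K_{\nabla\Eef(p)}$ and $H^s=\Hef+K(P)$, acting on $L^2(\R^3)\otimes\Fo^s$. Put
\[
\xi_t(z)=\exp\big(i\vartheta_t^{\{|k|<\s\}}\big)\,W(\one_{0,\s}\beta_t)\Omega,\qquad\psi_t=Q_t\big(\chi(p)\,\xi_t\,\mu\big).
\]
For $\beta\in L^2(\{|k|<\s\})$, and with all functions restricted to the soft modes,
\begin{align*}
K_yW(\beta)\Omega&=W(\beta)\big(b^*(\omega_y(\beta-f_y))+\|\omega_y^{1/2}(\beta-f_y)\|^2\big)\Omega,\\
\partial_tW(\beta)\Omega&=W(\beta)\big(b^*(\dot\beta)+i\im\la\beta,\dot\beta\ra\big)\Omega .
\end{align*}
Together with \eqref{Maxwell}, these identities give $i\dot\xi_t=K(p_t)\xi_t$. Since $\|\beta_t\|^2\le C|\ln\e|$, we have $\|(N+1)^m\psi_t\|=O(1)$ for each $m$.

The operator $K(p)$ depends on $p$ only through the coefficients $\nabla\Eef(p)$ and $\mathsf c(\nabla\Eef(p))$, which multiply $D$ and $\s$, respectively. Lemma \ref{lemQ} thus yields
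\begin{equation}\label{soft}
\|(N+1)(i\partial_t-H^s)\psi_t\|=O(\e^{1/2}\s).
\end{equation}

\smallskip
\noindent\emph{Step 2. The hard photons.}
Let $\tc\in C_c^\infty$ equal $1$ near $\cS$, with support in the interior of $\cS_+\cap\{\Eef=E\}$. Since $\Psi_\s$ is real and normalized, $\partial_j\Psi_\s\perp\Psi_\s$. Hence $\Xi_j=S_\s\partial_j\Psi_\s$ solves $L\Xi_j=\partial_j\Psi_\s$. By Proposition \ref{prop},
\[
\|\partial^m\Xi_j\|=O(\s^{-1-m/2})\qquad(m\le2).
\]
From $L\partial_i\Psi_\s=-w_i\Psi_\s$ and $L\partial_i\Xi_j=\partial_i\partial_j\Psi_\s-w_i\Xi_j$, we get $\|\tc\Psi_\s\|_*=O(1)$ and $\|\tc\Xi_j\|_*=O(\s^{-3/2})$. Define
\[
\cM=\cI[\tc\Psi_\s]-i\e\,\cI[\tc\Xi_j]\,(\partial_jV)(X),
\]
where $\cI[\cdot]$ is evaluated at $P$.

By Proposition \ref{prop}(1), $\tE+K_{\nabla E_\s}=E+K(p)+O(\s^2)$ on $\operatorname{supp}\tc$. For $F=\tc\Psi_\s$ and $F=\tc\Xi_j$, Lemma \ref{lemI} then gives
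\begin{equation}\label{inter}
H^V\cI[F]-\cI[F]H^s=\cI[LF]+[V(X),\cI[F]]+O\big(\s^2\sup_p\|F\|_*\big).
\end{equation}
For any bounded operator-valued function $B$ we have $[e^{i\eta\cdot X},B(P)]=(B(P-\e\eta)-B(P))e^{i\eta\cdot X}$. Using \eqref{Vhyp}, Taylor's formula and $\partial_j\cI[F]=\cI[\partial_jF]$, we find
\begin{align*}
[V(X),\cI[\tc\Psi_\s]]&=i\e\,\cI[\partial_j(\tc\Psi_\s)]\,(\partial_jV)(X)+O(\e^2),\\
[V(X),\cI[\tc\Xi_j]]&=O(\e\s^{-3/2}),\\
\cI[\tc\Xi_j]\,[H^s,(\partial_jV)(X)]&=O(\e\s^{-1}).
\end{align*}
In \eqref{inter}, $LF=0$ for $F=\tc\Psi_\s$, and $LF=\tc\,\partial_j\Psi_\s$ for $F=\tc\Xi_j$. The terms $\e\,\cI[\tc\,\partial_j\Psi_\s](\partial_jV)(X)$ therefore cancel, and
\[
H^V\cM-\cM H^s=i\e\,\cI[(\partial_j\tc)\Psi_\s]\,(\partial_jV)(X)+O\big(\s^2+\e\s^{1/2}+\e^2\s^{-3/2}\big).
\]

Applied to $\psi_t$, the first term on the right is $O(\e^{3/2})$. To see this, choose $\chi_1\in C_c^\infty$ equal to $1$ on $\cS$ and vanishing on $\operatorname{supp}\nabla\tc$. Insert the factor $1-\chi_1(P)$ to the left of $(\partial_jV)(X)$ and commute it to the right, at a cost $O(\e)$. Since $\chi_1(p_t)=1$ wherever $\chi(p)\mu\ne0$, Lemma \ref{lemQ} gives $(N+1)(1-\chi_1(P))\psi_t=O(\e^{1/2})$.

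Duhamel's formula and \eqref{soft} now yield
\begin{equation}\label{Duh}
\begin{aligned}
\|e^{-itH^V}\cM\psi_0-\cM\psi_t\|&=t\,O\big(\s^2+\e\s^{1/2}+\e^2\s^{-3/2}+\e^{3/2}+\e^{1/2}\s\big)\\
&=O(\e^{1/10}).
\end{aligned}
\end{equation}

\smallskip
\noindent\emph{Step 3. Identification of $\cM\psi_t$.}
We have $\cM\psi_t=(\tc\Psi_\s)(P)\otimes\psi_t+O(\s+\e/\s)$. By Proposition \ref{prop}(3), $[\tc\Psi_\s]=O(\s^{-1/2})$. Lemma \ref{lemQ} gives
\begin{equation}\label{Mpsi}
\cM\psi_t=Q_t\big(\chi(p)\,\Psi_\s(p_t)\otimes\xi_t\,\mu\big)+O(\e^{1/5}).
\end{equation}

Let $I=\{\s\le|k|<1\}$. By \eqref{rbound} and \eqref{phase}, both $\la f_t,r_t\ra_I$ and $\vartheta_t^I$ are $O(\e/\s)$. By \eqref{Hfbound} and \eqref{rbound},
\[
\|(W(\one_Ir_t)-1)\Psi_\s(p_t)\|\le C\||k|^{-1/2}\one_Ir_t\|\le C\e\s^{-3/2}.
\]
Now $W(\one_I\beta_t)W(-\one_If_t)$ equals $W(\one_Ir_t)$ times a phase of size $|\im\la f_t,r_t\ra_I|$. With \eqref{Phi}, we conclude that
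\begin{equation}\label{Gamma}
\Gamma_t(z)=\Psi_\s(p_t)\otimes\xi_t(z)+O(\e^{1/10}),
\end{equation}
uniformly in $z$. Hence $\cM\psi_t=Q_t(\chi(p)\Gamma_t\mu)+O(\e^{1/10})$.

Finally, the derivatives of each fixed order of $y\mapsto W(\one_{\rho,\s}f_y)\Omega$ are bounded by powers of $|\ln\rho|$. It follows that $[\chi\Psi_\s\otimes W(\one_{\rho,\s}f)\Omega]=O(\s^{-1/2})$. Lemma \ref{lemQ} and \eqref{Phi} give
\begin{equation}\label{JQ}
\cJ^\rho Q_t\mu=Q_t\big(\chi(p_t)\Phi^\rho(p_t)\mu\big)+O(\e^{1/5}).
\end{equation}
At $t=0$, this shows that $\cM\psi_0=\cJ^\rho Q\mu+O(\e^{1/10})$. The theorem now follows from \eqref{Duh}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mu=\one_{\Lambda_T}Q^*u$ and $a=a_1(q_t)a_2(p_t)$. Apply Theorem \ref{thm3} to $\mu$, then Lemma \ref{lemQ}, and then Theorem \ref{thm3} to $a\mu$. Up to errors of the allowed size,
\[
a_1(X)a_2(P)\Psi(t)\approx Q_t\big(\chi(p)\Gamma_t\,a\mu\big)\approx e^{-itH^V}\cJ^\rho Q(a\mu).
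\]
The scalar product of $\Psi(t)$ with the last vector is $\la\chi(P)^2u,Q(a\mu)\ra=\la Q^*u,a\mu\ra$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec4}

Write $\tau=\e t$ and $t_1=\e^{-10/11}$, and fix $\theta\in(\frac1{11},\frac1{10})$. Let $\tau_0<\frac12$ be so small that $\Lambda_{\tau_0}=\R^6$. Since $d_\rho\le2$, we may assume that $\tau\le\tau_0$ and that $\e$ is small.

By \eqref{Phi}, \eqref{Gamma} and the Weyl relations, the vectors $\Gamma_t$ and $\Phi^\rho(p_t)$ are, up to $C\e^\theta$, the images of $e^{i\Theta_t}W(\one_{0,\s}r_t)\Omega$ and $\Omega$ under the same isometry. Here $\s\approx\e^{3/5}$ as before, and
\[
\Theta_t=\vartheta_t^{\{|k|<\s\}}+\im\la f_t,r_t\ra_{\{\rho\le|k|<\s\}} .
\]
Put
\[
\Delta_t(z)=\big\|\chi(p)\,e^{i\Theta_t}W(\one_{0,\s}r_t)\Omega-\chi(p_t)\,\Omega\big\| .
\]
We apply Theorem \ref{thm3} and \eqref{JQ}, with the Liouville measure for the upper bound and with point masses for the lower bound. This gives
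\begin{equation}\label{dsup}
\big|d_\rho(t)-\sup_z\Delta_t(z)\big|\le C\e^\theta .
\end{equation}
For $t\ge t_1$, the right side is at most $C\e^{\theta-1/11}\tau$, which is negligible.

\smallskip
\noindent\emph{Upper bound for $t\ge t_1$.}
Let $\rho=\e$. By \eqref{rbound}, $\|r_t\|^2\le C\tau^2\ln(1/\tau)$. The modes $|k|<\e$ contribute at most $C\tau$ to $\Theta_t$, by \eqref{Maxwell}. The other modes contribute at most $C\tau^2\ln(1/\tau)$, by \eqref{rbound} and \eqref{phase}. Also $|\chi(p_t)-\chi(p)|\le C\tau$. Hence $\Delta_t\le C\tau\sqrt{\ln(1/\tau)}$.

\smallskip
\noindent\emph{Upper bound for $1\le t\le t_1$.}
Here we choose instead $\s=2^{-n}\s_0$ in $[\e,2\e)$, and set $F=\chi\,\Psi_\s\otimes W(\one_{\e,\s}f)\Omega$. By \eqref{Phi}, Proposition \ref{prop} and \eqref{split},
\[
\|F-\chi\Phi^\e\|\le C\e|\ln\e|^{1/2},\qquad\|\nabla F\|\le C|\ln\e|^{1/2},\qquad\|(H(p)-E(p))F\|\le C\e .
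\]
Thus $\|H^VF(P)-F(P)\Hef\|\le C\e|\ln\e|^{1/2}$, and Duhamel's formula gives $d_\e(t)\le C\e(1+t)|\ln\e|^{1/2}$. Since $|\ln\e|\le11\ln(1/\tau)$ in this range, part (1) follows.

\smallskip
\noindent\emph{Lower bound for $t\ge t_1$.}
Fix $z$ with $\nabla V(q)\ne0$, $\chi(p)\ne0$ and $p\ne0$. Since $D^2E$ is positive definite and $\nabla E(0)=0$, the velocity $y=\nabla E(p)$ and the acceleration $a=-D^2E(p)\nabla V(q)$ are both nonzero. For $|k|<1$, the functions
\[
\omega_0f_0=-y\cdot g,\qquad \e^{-1}\dot f_0=-\frac{a\cdot g}{\omega_y}-\frac{(y\cdot g)(a\cdot k)}{\omega_y^2}
\]
are homogeneous of degrees $-\frac12$ and $-\frac32$. Neither vanishes almost everywhere; for the second, consider $k$ nearly orthogonal to $a$.

Let $k_0=\e\tau^{-1/2}$ and $k_1=\e\tau^{-3/4}$, and note that $k_1<\s$. For $|k|\le k_1$ we have $|k|t\le\tau^{1/4}$, so \eqref{r} gives
\begin{align*}
|r_t-it\,\omega_0f_0|&\le C\tau^{1/4}\,t\,|k|^{-1/2}&&(|k|<\rho),\\
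|r_t+t\dot f_0|&\le C\tau^{1/4}\,\tau\,|k|^{-3/2}&&(|k|\ge\rho).
\end{align*}
Decrease $\tau_0$ if necessary. If $\rho\ge k_0$, integration over $|k|<k_0$ gives $\|\one_{0,\s}r_t\|^2\ge c\tau$. If $\rho<k_0$, integration over $k_0\le|k|\le k_1$ gives $\|\one_{0,\s}r_t\|^2\ge c\tau^2\ln(1/\tau)$. Projecting onto $\Omega^\perp$, we obtain in both cases
\[
\Delta_t(z)^2\ge\chi(p)^2\big(1-e^{-\|\one_{0,\s}r_t\|^2}\big)\ge c\,\tau^2\ln(1/\tau).
\]
By \eqref{dsup}, this proves (2) for $t\ge t_1$.

\smallskip
\noindent\emph{Lower bound for $1\le t\le t_1$.}
By unitarity, $d_\rho(t+s)\le d_\rho(t)+d_\rho(s)$. Choose an integer $n$ with $nt\in[t_1,2t_1]$. The previous case gives
\[
d_\rho(t)\ge n^{-1}d_\rho(nt)\ge c\,\e t\,|\ln\e|^{1/2}\ge c\,\tau\sqrt{\ln(1/\tau)} .
\]
This completes the proof. \qed

\section{Regularity of the mass shell}\label{sec5}

In this section we prove Proposition \ref{prop}. Throughout, $|p|\le1$. We consider the conditions
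\begin{itemize}
\item[(R1)] $E_\s(p)$ is a simple eigenvalue, at distance at least $\gamma\s$ from the rest of the spectrum of $H_\s(p)$;
\item[(R2)] $E_\s(p-k)\ge E_\s(p)-\nu|k|$ for all $k\in\R^3$;
\item[(R3)] $|D^2E_\s(p)|\le M$.
\end{itemize}
Here $\nu<1$. Conditions (R1) and (R2) imply that $E_\s$ is analytic near $p$ and that $|\nabla E_\s(p)|\le\nu$.

\begin{lemma}\label{lemC}
Assume {\rm(R2)} at $p$, with $\s$ small. Then, for $0\le\s'<\s$ and all $k$,
\[
E_{\s'}(p-k)\ge E_\s(p)-\nu|k|-C\s,\qquad E_{\s'}(p)\le E_\s(p)+C\s^2 .
\]
\end{lemma}

\begin{proof}
For $0<\delta<1$, the Schwarz inequality and \eqref{Hfbound} give
\[
H_{\s'}(p-k)\ge(1-\delta)H_\s(p-k-P_f^s)+H_f^s-C\delta^{-1}\s(H_f^s+\s).
\]
By (R2) and $|P_f^s|\le H_f^s$, we have $H_\s(p-k-P_f^s)\ge E_\s(p)-\nu|k|-\nu H_f^s$. The choice $\delta=C\s/(1-\nu)$ proves the first claim. For the second, use trial states containing no soft photons.
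\end{proof}

The next lemma sharpens the perturbation estimate in \cite[Section 5]{BCFFS} to analyticity on the scale $\s^{1/2}$.

\begin{lemma}\label{lemA}
Assume {\rm(R1)} at $p$, and assume that
\begin{equation}\label{form}
\pm w_j\le M'\s^{-1/2}(L+\s),\qquad j=1,2,3.
\end{equation}
Then, within a distance $c\s^{1/2}$ of $p$, {\rm(R1)} holds with $\gamma/2$, and
\begin{equation}\label{Cauchy}
\begin{gathered}
|\partial^mE_\s|\le C_m\s^{1-m/2}\quad(m\ge2),\\
\|\partial^m\Psi_\s\|+\s\|\partial^mS_\s\|\le C_m\s^{-m/2}\quad(m\ge0).
\end{gathered}
\end{equation}
The constants $c$ and $C_m$ depend only on $\gamma$ and $M'$.
\end{lemma}

\begin{proof}
By \eqref{shift}, $H_\s(p+k)=E_\s(p)+k\cdot\nabla E_\s(p)+\frac12k^2+(L+k\cdot w)$. For complex $k$ with $|k|\le2c\s^{1/2}$, \eqref{form} gives
\[
\|(L+\s)^{-1/2}\,k\cdot w\,(L+\s)^{-1/2}\|\le CcM'.
\]
If $c$ is small, the resolvent of $L+k\cdot w$ is therefore bounded by $C/\s$ on the annulus $\gamma\s/8\le|\zeta|\le3\gamma\s/4$. The enclosed eigenvalue is simple. This eigenvalue, its projection and its reduced resolvent are analytic in $k$, and are bounded by $C\s$, $C$ and $C/\s$, respectively. For real $k$, the min-max principle shows that it is the lowest eigenvalue, with a gap of at least $\gamma\s/2$.

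Cauchy's estimates now give \eqref{Cauchy}. For the real normalized eigenvector we use $\partial_j\Psi_\s=(\partial_j\Pi)\Psi_\s$, where $\Pi$ is the eigenprojection.
\end{proof}

\begin{proposition}\label{propInd}
Let $\bar\alpha,M,\kappa>0$, $0<\nu<1$ and $\gamma=(1-\nu)/4$. There is $\s_*>0$ with the following property. Let $\alpha\le\bar\alpha$, $\s_0\le\s_*$ and $\s_n=2^{-n}\s_0$. Put $R_n=R+\kappa\s_n^{1/2}$, where $R>0$ and $R_0\le1$.

If {\rm(R1)--(R3)} hold for $\s=\s_0$ and all $|p|\le R_0$, then they hold for $\s=\s_n$ and all $|p|\le R_n$, with constants $\gamma$, $(1+\nu)/2$ and $M+\frac14$. Moreover, $|D^2E_{\s_n}-D^2E_{\s_0}|\le\frac14$ on that ball.
\end{proposition}

\begin{proof}
Suppose that (R1)--(R3) hold for $\s=\s_n$ and $|p|\le R_n$, with constants $\gamma$, $\nu_n\le(1+\nu)/2$ and $M+\frac14$. Put
\[
\s'=\s/2,\qquad h=(R_n-R_{n+1})/4,\qquad B_j=\{|p|\le R_n-jh\}.
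\]
Note that $h$ is a fixed multiple of $\s^{1/2}$. The constants below depend only on $\bar\alpha,M,\kappa,\nu$, and $\s$ is small compared with them.

\smallskip
\noindent\emph{Step 1. The form bound.}
For $p\in B_1$ and $|k|=h$, (R3) gives
\[
H_\s(p+k)\ge E_\s(p+k)\ge E_\s(p)+k\cdot\nabla E_\s(p)-C\s .
\]
By \eqref{shift}, this implies \eqref{form}. Hence \eqref{Cauchy} holds on $B_1$.

\smallskip
\noindent\emph{Step 2. The second spectral value.}
Let $p\in B_1$, $y=\nabla E_\s(p)$ and $W=W(\one_{\s',\s}f_y)$. Then $W^*DW=P_f^s+Y$, where
\[
Y=\phi\big(\one_{\s',\s}(kf_y-g)\big)+d,\qquad d\in\R^3,\quad|d|\le C\s .
\]
By \eqref{split}, $W^*(H_{\s'}(p)-\tE)W=G+B$ as quadratic forms, with
\begin{align*}
G&=L+d\Gamma(\omega_y)-w\cdot P_f^s+\tfrac12(P_f^s)^2=H_\s(p-P_f^s)+H_f^s-E_\s(p),\\
B[\psi]&=-\re\la Y\psi,(w-P_f^s)\psi\ra+\tfrac12\|Y\psi\|^2 .
\end{align*}
On the soft vacuum, $G=L$. By (R2), $G\ge(1-\nu_n)H_f^s$, and $(1-\nu_n)\s'\ge\gamma\s$. Thus $G$ has the simple lowest eigenvalue $0$, with a gap of at least $\gamma\s$.

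Write $\|\psi\|_G^2=\la\psi,(G+\s)\psi\ra$. By \eqref{Hfbound},
\[
\|Y\psi\|\le C\s^{1/2}\|(H_f^s+\s)^{1/2}\psi\|\le C\s^{1/2}\|\psi\|_G .
\]
Let $\eta=c\s^{1/2}$, with $c$ small, and let $\pi_j=\one(H_f^s\le j\eta)$ for $j=1,2$. These projections commute with $G$, $L$ and $w$. Since $Y$ changes $H_f^s$ by at most $\s\le\eta$,
\begin{align*}
\la Y\psi,(w-P_f^s)\psi\ra={}&\la Y\psi,(w-P_f^s)(1-\pi_1)\psi\ra-\la Y\psi,P_f^s\pi_1\psi\ra\\
&+\la\pi_1Y\pi_2\psi,w\pi_1\psi\ra .
\end{align*}
We have $(w-P_f^s)^2\le C(G+1)$, and $G\ge(1-\nu_n)\eta$ on the range of $1-\pi_1$. So the first term is at most $C\s^{1/2}\eta^{-1/2}\|\psi\|_G^2$ in modulus. The second is at most $C\s^{1/2}\|\psi\|_G^2$.

On the range of $\pi_2$, \eqref{form} gives $\pm w\cdot P_f^s\le\frac12(L+\s)$ if $c$ is small, and hence $L+\s\le2(G+\s)$. Moreover, $\|Y\pi_2\|\le C(\s\eta)^{1/2}$, and $Y$ commutes with $L$. By \eqref{form} again, the third term is at most $C\eta^{1/2}\|\psi\|_G^2$.

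Altogether, $|B[\psi]|\le C\s^{1/4}\|\psi\|_G^2$. The second min-max value of $H_{\s'}(p)$ is therefore at least $\tE+\gamma\s-C\s^{5/4}$.

\smallskip
\noindent\emph{Step 3. The ground state.}
Put $\Omega_n(p)=W\Omega$ and $A_n^2=1+\sup_{B_1}\|\nabla\Psi_\s\|^2$. By \eqref{Cauchy}, $A_n\le C\s^{-1/2}$. We have $K_y\Omega_n=0$ and $\|(N+1)^3\Omega_n\|\le C$. By Lemma \ref{lemI}, the vector $\zeta=\cI[\Psi_\s]\Omega_n$ satisfies
\[
\|(H_{\s'}(p)-\tE)\zeta\|\le C\s^2A_n,\qquad\|\zeta-\Psi_\s\otimes\Omega_n\|\le C\s A_n .
\]
Together with Step 2, this proves (R1) for $\s'$ on $B_1$. Let $\Psi_{\s'}$ be the normalized projection of $\Psi_\s\otimes\Omega_n$ onto the ground state space. It is real and smooth in $p$. With $\Upsilon_n=\Psi_{\s'}-\Psi_\s\otimes\Omega_n$, the spectral theorem gives
\begin{equation}\label{sup}
\s^{-1}|E_{\s'}-\tE|+\|\Upsilon_n\|\le C\s A_n\qquad\text{on }B_1 .
\end{equation}

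\smallskip
\noindent\emph{Step 4. Derivatives.}
By Lemma \ref{lemC} and (R3), for $p\in B_2$ and $|k|=h$,
\[
H_{\s'}(p+k)\ge E_{\s'}(p)+k\cdot\nabla E_\s(p)-C\s .
\]
The expectation in $\Psi_{\s'}(p)$ gives $|\nabla E_{\s'}-\nabla E_\s|\le C\s^{1/2}$ on $B_2$. The same inequality then gives \eqref{form} for $\s'$, and hence \eqref{Cauchy} for $\s'$.

By scaling, the derivatives of $y\mapsto W(\one_{\s',\s}f_y)\Omega$ are bounded uniformly in $\s$. Consequently, on $B_2$, the derivatives of order $m\ge2$ of both $\s^{-1}(E_{\s'}-\tE)$ and $\Upsilon_n$ are bounded by $C_m\s^{-m/2}$. We rescale a ball of radius $h$ to unit size and interpolate between \eqref{sup} and a derivative of high order, using the Landau--Kolmogorov inequality. For all $m\geq0$ and $0<\delta<1$, this gives
\begin{equation}\label{der}
\s^{-1}|\partial^m(E_{\s'}-\tE)|+\|\partial^m\Upsilon_n\|\le C_{m,\delta}\,(\s A_n)^{1-\delta}\s^{-m/2}\qquad\text{on }B_3 .
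\end{equation}
By \eqref{Cauchy}, $|D^2(\tE-E_\s)|\le C\s^{1/2}$. Taking $m=2$ and $\delta=\frac13$ in \eqref{der}, we get
\[
|D^2E_{\s'}-D^2E_\s|\le C\s^{1/3}\qquad\text{on }B_3 .
\]

Finally, (R2) holds for $\s'$ on $B_4$ with $\nu_{n+1}=\nu_n+C\s^{1/2}$. For $|k|\le h$, this follows from the bound on $\nabla E_{\s'}$. For $|k|\ge h$, it follows from Lemma \ref{lemC}, since $\s\le C\s^{1/2}|k|$. The increments $C\s_n^{1/3}$ and $C\s_n^{1/2}$ have arbitrarily small sums if $\s_*$ is small. This closes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
We verify the hypothesis of Proposition \ref{propInd} in two cases, and take $\cS_+=\{|p|\le R\}$.

\smallskip
\noindent\emph{Small coupling.}
Given $R<1$, fix $R<R'<R''<\nu<1$ and $\bar\alpha=\kappa=1$, $M=2$. Fix $\s_0\le\s_*$ with $R_0\le R'$. At $\alpha=0$,
\begin{equation}\label{free}
H_{\s_0}(p-k)\ge\tfrac12p^2-|p||k|+(1-|p|)H_f .
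\end{equation}
So, for $|p|\le R''$, the ground state is $\Omega$, with a gap of at least $(1-R'')\s_0$. By regular perturbation theory, (R1) holds on this ball for small $\alpha$, and $E_{\s_0}\to\frac12p^2$ in $C^2$ as $\alpha\to0$. This gives (R3), and also (R2) for $|p|\le R'$ and $|k|\le R''-R'$. For larger $k$, (R2) follows from \eqref{free} and
\[
H_{\s_0}\ge(1-C\sqrt\alpha)\,H_{\s_0}|_{\alpha=0}-C\sqrt\alpha .
\]
For small $\alpha$ we also obtain $D^2E_{\s_n}\ge\frac12$ on $\cS_+$.

\smallskip
\noindent\emph{Arbitrary coupling.}
By Lemma \ref{lemB} below, (R1) holds at $p=0$ with $\gamma=\frac12$, for all small $\s$. By \eqref{mass}, $E_\s$ attains its minimum at $0$. Hence $\nabla E_\s(0)=0$, and \eqref{shift} gives \eqref{form} at $p=0$ with $M'=1$.

Lemma \ref{lemA} provides $\kappa$ and $M$, independent of $\s$, such that (R1) with $\gamma=\frac14$ and (R3) hold for $|p|\le4\kappa\s^{1/2}$. For $|p|\le2\kappa\s^{1/2}$ and small $\s$, (R2) holds with $\nu=\frac12$. Indeed, for $|k|\le|p|$ we use $|\nabla E_\s|\le C\s^{1/2}$. For $|k|\ge|p|$ we use
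\[
E_\s(p-k)\ge E_\s(0)\ge E_\s(p)-\tfrac12p^2 .
\]
Proposition \ref{propInd} therefore applies with $\s_0$ small and $R=\kappa\s_0^{1/2}$.

\smallskip
\noindent\emph{The estimates.}
Constants may now depend on $\s_0$. Part (4) is contained in \eqref{Cauchy}. Since $\Omega_n$ is real and normalized, $\nabla\Omega_n\perp\Omega_n$, and by (R3), $\|\nabla\Omega_n\|\le C$. Thus $\|\nabla(\Psi_{\s_n}\otimes\Omega_n)\|^2\le\|\nabla\Psi_{\s_n}\|^2+C$. With \eqref{der} for $m=1$, this gives
\[
A_{n+1}^2\le(1+C\s_n^{1/3})(A_n^2+C).
\]
Hence $A_n^2\le C(n+1)$, which is the first bound in (3). The right side of \eqref{der} is therefore at most $C_{m,\delta}\s^{1-\delta-m/2}$, for every $\delta>0$.

Suppose that $|\partial^mE_\s|\le C_m(1+\s^{a-m/2})$ for all $m$ and all $\s=\s_n$, with some $a\in[1,2)$. By \eqref{Cauchy}, this holds for $a=1$. The chain rule gives $|\partial^m\mathsf c(\nabla E_\s)|\le C_m(1+\s^{a-1/2-m/2})$. Then \eqref{der} yields
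\[
|\partial^m(E_{\s/2}-E_\s)|\le C_m(\s+\s^{a'-m/2}),\qquad a'=\min(a+\tfrac12,\,2-\delta).
\]
Summing over the scales, we may replace $a$ by any number below $a'$. After three iterations,
\begin{equation}\label{Einc}
|\partial^m(E_{\s/2}-E_\s)|\le C_{m,\delta}(\s+\s^{2-\delta-m/2}).
\end{equation}
Interpolation between $m=3$ and $m=4$ shows that $E_\s$ converges in $C^{3,\theta}$ for every $\theta<1$. By Lemma \ref{lemC}, the limit is $E$. The case $m=1$ gives $|\nabla E_\s-\nabla E|\le C\s$.

We may now replace $\nabla E_\s$ by $\nabla E$ in \eqref{sup}. This proves (2), and it gives
\[
E_{\s/2}-E_\s=-\tfrac\s2\,\mathsf c(\nabla E)+O(\s^{2-\delta}).
\]
Summation proves the last bound in (1). For arbitrary $\alpha$, \eqref{mass} shows that $D^2E(0)$ is positive definite, and we shrink $\cS_+$ so that $D^2E$ remains so.

Finally, \eqref{Einc} implies $\|\partial^m\Omega_n\|\le C_\delta\s_n^{-\delta}$ for $m\le3$. Differentiating $\Psi_{\s_{n+1}}=\Psi_{\s_n}\otimes\Omega_n+\Upsilon_n$, we get
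\[
\|\partial^m\Psi_{\s_{n+1}}\|\le\|\partial^m\Psi_{\s_n}\|+C_\delta\s_n^{-\delta}\sum_{j<m}\|\partial^j\Psi_{\s_n}\|+C_\delta\s_n^{1-\delta-m/2}.
\]
Summing over $n$, first for $m=2$ and then for $m=3$, completes the proof of (3).
\end{proof}

\appendix

\section{Proof of Estimate \eqref{mass}}\label{appA}

The inequality $E(p)\ge E(0)$ is known \cite{Hi}. We work in the representation in which \cite{Hi} proves positivity, and we keep the remainder in the diamagnetic inequality. All one-photon functions are restricted to $|k|\ge\s$.

The space $\hh_\R=\{h:h(-k,\lambda)=-\overline{h(k,\lambda)}\}$ is a real form of the one-photon space. It contains $ig_j$, and it is invariant under multiplication by $|k|$ and by $ik_j$. Realize $\Fo_\s$ as the Gaussian $L^2$-space in which the fields $\phi(h)$, $h\in\hh_\R$, are real multiplication operators. Write $\mathbb E$ for the Gaussian expectation, and set
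\[
\nabla F(\phi(h_1),\dots,\phi(h_n))=\sum_i(\partial_iF)\,h_i .
\]
Then $b(h)\psi=\la h,\nabla\psi\ra$ and $\la\psi,d\Gamma(a)\psi\ra=\mathbb E\la\nabla\psi,a\nabla\psi\ra$. Moreover,
\[
v_0:=-P_f+\phi(g)=i\big(\mathcal Y-\phi(ig)\big),\qquad\mathcal Y=d\Gamma(ik)+2b(ig),
\]
and each component of $\mathcal Y$ is a real derivation.

Let $\psi$ be a normalized polynomial in fields with compactly supported $h_i\in\hh_\R$. Such vectors form a form core for $H_\s(p)$. Since $\psi\ne0$ almost everywhere, we may write $\psi=\varrho e^{i\zeta}$ with $\varrho=|\psi|$. The function $\varrho$ lies in the form domain and obeys the chain rule, as one sees by approximating it with $(|\psi|^2+\delta^2)^{1/2}$. Derivatives of $\zeta$ are defined by $\partial\zeta=\im(\partial\psi/\psi)$. We have
\[
\nabla\psi=e^{i\zeta}(\nabla\varrho+i\varrho\nabla\zeta),\qquad (p+v_0)\psi=e^{i\zeta}\big((p-\mathcal Y\zeta)\varrho+v_0\varrho\big).
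\]
Here $\nabla\varrho$ and $\nabla\zeta$ take values in $\hh_\R$, and $v_0\varrho$ is purely imaginary. Therefore
\[
\la\psi,H_\s(p)\psi\ra=\la\varrho,H_\s(0)\varrho\ra+\tfrac12\mathbb E\,\varrho^2|p-\mathcal Y\zeta|^2+\mathcal D,\qquad\mathcal D:=\mathbb E\,\varrho^2\||k|^{1/2}\nabla\zeta\|^2 .
\]
Put $s=\la\psi,v_0\psi\ra=-\mathbb E\,\varrho^2\mathcal Y\zeta$. By Jensen's inequality, the middle term is at least $\frac12|p+s|^2$.

For $h\in\hh_\R$ we have $\la h,k_jh\ra=0$ and $\re\la g_j,h\ra=0$. Hence
\begin{align*}
|\la\psi,P_{f,j}\psi\ra|&=2\,\big|\re\mathbb E\la\nabla\varrho,ik_j\varrho\nabla\zeta\ra\big|\le2\la\psi,H_f\psi\ra^{1/2}\,\mathcal D^{1/2},\\
|\la\psi,\phi(g_j)\psi\ra|&=2\,\big|\re\mathbb E\,\varrho^2\la g_j,i\nabla\zeta\ra\big|\le2\||k|^{-1/2}g_j\|\,\mathcal D^{1/2}.
\end{align*}
Thus $|s|^2\le\varkappa\mathcal D$, where $\varkappa=C(\alpha+\la\psi,H_\s(p)\psi\ra)$. It follows that
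\[
\la\psi,H_\s(p)\psi\ra\ge E_\s(0)+\tfrac12|p+s|^2+\frac{|s|^2}{\varkappa}\ge E_\s(0)+\frac{p^2}{2+\varkappa}.
\]
Taking a minimizing sequence proves \eqref{mass}. \qed

\section{The gap at zero momentum}\label{appB}

We adapt the infrared bound of \cite{HS1} and the compactness method of \cite{Ge} to a spectral subspace.

\begin{lemma}\label{lemB}
Let $\alpha>0$ and $L=H_\s(0)-E_\s(0)$. For all sufficiently small $\s>0$, the projection $\Pi_\s=\one(L\le\s/2)$ has rank one.
\end{lemma}

\begin{proof}
By \eqref{mass} and \eqref{shift}, $\pm k\cdot v\le L+\frac12k^2$ for all $k$. The resolvent $G_k=(H_\s(-k)+|k|-E_\s(0))^{-1}$ satisfies $\|G_k\|\le|k|^{-1}$. For $\s\le|k|\le1$, the preceding inequality also gives
\[
G_k^{-1}\ge\tfrac12(L+|k|),\qquad\|(L+|k|)^{-1/2}\,v\,(L+|k|)^{-1/2}\|\le C|k|^{-1/2}.
\]
Since $\|(L+|k|)^{1/2}\Pi_\s\|\le C|k|^{1/2}$, we obtain $\|G_kv\Pi_\s\|\le C|k|^{-1/2}$.

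Let $\psi\in\operatorname{Ran}\Pi_\s$ be normalized. For almost every $|k|\ge\s$, the pull-through formula reads $b(k)\psi=G_k\big(b(k)L\psi-g(k)\cdot v\psi\big)$. We iterate it, using $\|L^n\psi\|\le(\s/2)^n$. The remainder tends to zero in $L^2(dk)$, because the photon number is bounded by $H_f/\s$ on $\Fo_\s$. Hence
\[
b(k)\psi=-g(k)\cdot Z(k),\qquad Z(k)=\sum_{n\ge0}G_k^{n+1}\,v\,L^n\psi,\qquad\|Z(k)\|\le C|k|^{-1/2}.
\]
In particular $\|b(k)\psi\|\le C|k|^{-1}\one_{0,1}(k)$, and so $\la\psi,d\Gamma(1)\psi\ra\le C$.

Fix $\delta>0$. By the resolvent identity, $Z$ is Lipschitz on $\{\delta\le|k|\le1\}$, uniformly in $\psi$ and in $\s\le\delta$. Partition this shell into finitely many small cells $I$, and let $\pi$ be the projection in $\hh$ onto the span of the functions $\one_Ig_j$. Approximating $Z$ by a constant on each cell, we get $\la\psi,d\Gamma(1-\pi)\psi\ra\le C\delta$ if the cells are small enough. The projection $\Gamma(\pi)\one(d\Gamma(1)\le n)$ has finite rank, and
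\[
1-\Gamma(\pi)\one(d\Gamma(1)\le n)\le d\Gamma(1-\pi)+n^{-1}d\Gamma(1).
\]
Therefore every normalized sequence $\psi_j\in\operatorname{Ran}\Pi_{\s_j}$ with $\s_j\to0$ is relatively compact in $\Fo$.

By Lemma \ref{lemC} with $\nu=0$,
\[
\la\psi_j,H(0)\psi_j\ra\le E_{\s_j}(0)+C\s_j\le E(0)+C\s_j .
\]
By lower semicontinuity, each limit point is a ground state of $H(0)$. If $\Pi_{\s_j}$ had rank at least two along such a sequence, we would obtain two orthonormal ground states of $H(0)$. This contradicts \cite{Hi}. Since $\Pi_\s\ne0$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} A. Abdesselam, D. Hasler, \emph{Analyticity of the ground state energy for massless Nelson models}, Comm. Math. Phys. 310 (2012).

\bibitem{BCFFS} V. Bach, T. Chen, J. Faupin, J. Fr\"ohlich, I.M. Sigal, \emph{Effective dynamics of an electron coupled to an external potential in non-relativistic QED}, Ann. Henri Poincar\'e 14 (2013); arXiv:1202.3189.

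\bibitem{BCFS} V. Bach, T. Chen, J. Fr\"ohlich, I.M. Sigal, \emph{The renormalized electron mass in non-relativistic quantum electrodynamics}, J. Funct. Anal. 243 (2007).

\bibitem{BN} F. Bloch, A. Nordsieck, \emph{Note on the radiation field of the electron}, Phys. Rev. 52 (1937).

\bibitem{Ch} T. Chen, \emph{Infrared renormalization in non-relativistic QED and scaling criticality}, J. Funct. Anal. 254 (2008).

\bibitem{CFP} T. Chen, J. Fr\"ohlich, A. Pizzo, \emph{Infraparticle scattering states in non-relativistic QED: II. Mass shell properties}, J. Math. Phys. 50 (2009); arXiv:0709.2812.

\bibitem{DP} W. Dybalski, A. Pizzo, \emph{Coulomb scattering in the massless Nelson model II. Regularity of ground states}, arXiv:1302.5012.

\bibitem{FP} J. Fr\"ohlich, A. Pizzo, \emph{Renormalized electron mass in nonrelativistic QED}, Comm. Math. Phys. 294 (2010); arXiv:0908.1858.

\bibitem{Fu} S. Futakuchi, \emph{The effective mass of the Pauli--Fierz electron: a cutoff-independent lower bound and the breakdown of mass renormalization}, arXiv:2610.34125.

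\bibitem{Ge} C. G\'erard, \emph{On the existence of ground states for massless Pauli--Fierz Hamiltonians}, Ann. Henri Poincar\'e 1 (2000).

\bibitem{GP} F. Golse, T. Paul, \emph{The Schr\"odinger equation in the mean-field and semiclassical regime}, Arch. Ration. Mech. Anal. 223 (2017).

\bibitem{HS1} D. Hasler, O. Siebert, \emph{Ground states for translationally invariant Pauli--Fierz models at zero momentum}, arXiv:2007.01250.

\bibitem{HS2} D. Hasler, O. Siebert, \emph{Ground states for infrared renormalized translation-invariant non-relativistic QED}, arXiv:2207.09559.

\bibitem{Hi} F. Hiroshima, \emph{Fiber Hamiltonians in non-relativistic quantum electrodynamics}, J. Funct. Anal. 252 (2007); arXiv:math-ph/0607014.

\bibitem{Pi} A. Pizzo, \emph{One-particle (improper) states in Nelson's massless model}, Ann. Henri Poincar\'e 4 (2003).

\bibitem{Te} L. Tenuta, \emph{Quasi-static limits in nonrelativistic quantum electrodynamics}, arXiv:0707.1215.

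\bibitem{TT} L. Tenuta, S. Teufel, \emph{Effective dynamics for particles coupled to a quantized scalar field}, Comm. Math. Phys. 280 (2008).

\bibitem{TS} S. Teufel, H. Spohn, \emph{Semiclassical motion of dressed electrons}, Rev. Math. Phys. 14 (2002).

\end{thebibliography}

\end{document}
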